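\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\mz}{\mathbb Z}
\newcommand{\mq}{\mathbb Q}
\newcommand{\X}{\mathcal X}
\newcommand{\M}{\mathcal M}
\newcommand{\nt}{\widetilde{\tau}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\newcommand{\sumflat}{\sideset{}{^\flat}\sum}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{Mean values of Gauss sums of fixed order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We average the complete exponential sum of a monomial $ax^k$ over the modulus. For every even $k$ we obtain an asymptotic formula with a main term independent of $k$. It disproves Patterson's conjecture on sums of exponential sums in each even degree $k\ge 6$. We also show that the normalized Gauss sums of the Dirichlet characters of any fixed order $k\ge3$, ordered by conductor, are equidistributed.
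\end{abstract}

\maketitle

\section{Introduction and Main results}
The size of an individual sum $\sum_{x \bmod c}e(f(x)/c)$, where $f\in\mz[x]$ and $e(t)=e^{2\pi it}$, is well understood. Much less is known about cancellation among these sums as $c$ varies. For $f$ of degree $k\ge3$, numerical experiments led Patterson \cite{P3} to conjecture that
\begin{equation}\label{eq:conj}
\sum_{c\le X}\ \sum_{x \bmod c}e\Big(\frac{f(x)}{c}\Big)\sim \kappa(f)X^{\theta},
\end{equation}
with $\theta=1+2/k$ if $f(x)=f(r-x)$ for some integer $r$, and $\theta=1+1/k$ otherwise (see also Conjecture 1.1 of \cite{He}). Here we study the case of monomials of arbitrary degree. Fix $k\ge2$ and put
\[
S(a,c)=\sum_{x \bmod c}e\Big(\frac{ax^k}{c}\Big).
\]

\begin{theorem}\label{thm:main}
Let $a$ be a positive integer, and write $a=a_0a_1^2$ with $a_0$ squarefree. If $k$ is even, then as $X\to\infty$
\begin{equation}\label{eq:main}
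\sum_{c\le X}S(a,c)=\frac{1+i}{3\sqrt{a_0}}\,X^{3/2}+O_{a,k}\Big(X^{3/2}\frac{(\log\log X)^{k+1}}{\log X}\Big).
\end{equation}
If $k$ is odd, then \eqref{eq:main} holds with the main term omitted.
\end{theorem}

Negative $a$ are covered by complex conjugation. The closest earlier result is Patterson's formula \cite{P2} for $k=3$, whose main term has order $X^{4/3}$. A smoothed formula for $x^3-3x$ was recently given in \cite{C}. Livn\'e and Patterson \cite{LP} treated cubic sums over $\mq(e^{2\pi i/3})$, and Herman \cite{He} treated quartic sums over $\mq(i)$. We know of no earlier asymptotic formula over $\mz$ for a polynomial of degree at least five.

In higher degree, Fouvry and Michel \cite{FM} and Kowalski and Soundararajan \cite{KS} estimated the sum of the absolute values. For indecomposable $f$ and squarefree moduli, Theorem 1.1 of \cite{KS} gives the bound $X^{3/2}(\log X)^{-\gamma}$ with a small $\gamma>0$. This covers $x^k$ only when $k$ is prime. For Theorem \ref{thm:main} we have to exploit cancellation between different moduli.

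\begin{corollary}\label{cor:false}
The conjecture \eqref{eq:conj} is false in every even degree $k\ge6$. It fails for $f(x)=ax^k$ for every integer $a\neq0$.
\end{corollary}

\begin{proof}
We have $f(x)=f(-x)$, so \eqref{eq:conj} predicts the exponent $1+2/k\le4/3$. By Theorem \ref{thm:main} the exponent is $3/2$.
\end{proof}

The corollary leaves \eqref{eq:conj} open for generic polynomials, and for odd $k$ we obtain only an upper bound.

The sums $S(a,c)$ are built from the Gauss sums $\tau(\chi)$ of the Dirichlet characters with $\chi^k=\chi_0$, where $\chi_0$ is the principal character. For $\chi$ primitive, write $q_\chi$ for its conductor and $\nt(\chi)=\tau(\chi)/\sqrt{q_\chi}$. Let $\rho+2$ be the number of positive divisors of $k$. The number of primitive characters of order $k$ and conductor at most $X$ has order of magnitude $X(\log X)^\rho$. Our second result solves the analogue of Kummer's problem for this family.

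\begin{theorem}\label{thm:equi}
Let $k\ge3$. For all positive integers $j$ and $r$,
\begin{equation}\label{eq:weyl}
\sum_{q\le X}\ \sumstar_{\substack{\chi \bmod q\\ \chi^k=\chi_0}}\chi(r)\nt(\chi)^j\ll_{j,k,r}X(\log X)^{\rho-1/16},
\end{equation}
where the star denotes a sum over primitive characters. In particular, as $\chi$ runs over the primitive characters of order $k$, ordered by conductor, the numbers $\nt(\chi)$ are equidistributed on the unit circle.
\end{theorem}

If $E/\mq$ is an elliptic curve of conductor $N$ and $(q_\chi,N)=1$, then the root number of $L(E,\chi,s)$ is $\pm\chi(N)\nt(\chi)^2$, with a sign depending only on $E$. So \eqref{eq:weyl} also gives the equidistribution of these root numbers among the twists of order $k$.

For cubic characters of prime conductor, equidistribution is due to Heath-Brown and Patterson \cite{HP}. Patterson \cite{P1} extended this to the Gauss sums $g(\pi)$ of any order over a field containing the relevant roots of unity. However, $g(\pi)$ is formed with the additive character $e(\mathrm{Tr}(x/\pi))$. If $\pi$ has norm $p$ and $\chi_\pi$ is its residue symbol, then the classical Gauss sum is $\tau(\chi_\pi)=\chi_\pi(p/\pi)g(\pi)$. For $k=3,4,6$ reciprocity disposes of the extra factor. Already for $k=5$ it is a product of symbols like the spins of \cite{FIMR}, and we do not know how to remove it. We therefore estimate the prime moduli trivially. Up to the power of $\log\log X$, this accounts for the error term in \eqref{eq:main}.

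Both theorems rest on a large sieve inequality. Let $\X$ be the set of primitive characters $\chi$ with $\chi^k=\chi_0$ and $(q_\chi,2k)=1$, and let $\X(Q)$ be the subset with $q_\chi\le Q$. Let $\mathcal P_j$ be the set of $\xi\in\X$ such that $q_\xi$ is prime and $\xi^{2j}$ is nonprincipal. The failure of $\nt$ to be multiplicative is measured by the symbol
\[
[\xi,\chi]=\xi(q_\chi)\chi(q_\xi).
\]

\begin{theorem}\label{thm:sieve}
Let $j\ge1$ and $Q,L\ge2$, and put $\Delta(Q,L)=Q(\log Q)^k+L^kQ^{3/4}$. For arbitrary complex numbers $\alpha_\xi$ and $\beta_n$,
\begin{align}
\sum_{\chi\in\X(Q)}\Big|\sum_{\substack{\xi\in\mathcal P_j\\ q_\xi\le L}}\alpha_\xi[\xi,\chi]^j\Big|^2&\ll_k\Delta(Q,L)\sum_\xi|\alpha_\xi|^2,\label{eq:LS1}\\
\sum_{\chi\in\X(Q)}\Big|\sumflat_{n\le L}\beta_n\chi(n)\Big|^2&\ll_k\Delta(Q,L)\sum_n|\beta_n|^2,\label{eq:LS2}
\end{align}
where $\flat$ restricts the sum to squarefree integers prime to $2k$.
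\end{theorem}

Inequalities like \eqref{eq:LS2} go back to Elliott \cite{E}, and stronger ones for prime $k$ are in \cite{BR}. We include the short proof since we need composite $k$. The idea of extracting bilinear cancellation from the twisted multiplicativity of Gauss sums comes from \cite{HP}. Baier and Young \cite{BY} applied it to cubic Dirichlet characters, for which $[\xi,\chi]$ reduces to a single cubic residue symbol. There is no such reduction in general. We show instead that $[\xi,\chi]$ oscillates because a radical extension of $\mq$ of degree at least three is not abelian.

For two quadratic characters, $[\xi,\chi]$ is a sign determined by the conductors modulo $4$, and \eqref{eq:LS1} would be false. The quadratic characters are thus the only ones to escape cancellation, and they produce the main term in \eqref{eq:main}.

\section{Preliminaries}
Implied constants may depend on $k$ throughout. We write $\overline u$ for the inverse of an integer $u$ to the modulus at hand.

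\subsection{Characters of order dividing $k$}\label{sec:chars}
Each $\chi\in\X$ has squarefree conductor. It is a product of nonprincipal characters to distinct prime moduli, which we call its \emph{components}. A prime $p\nmid2k$ is the conductor of $n_p=(k,p-1)-1$ elements of $\X$, and we set $n_p=0$ for $p\mid2k$. Hence, for $Q\ge3$,
\begin{equation}\label{eq:count}
|\X(Q)|\ll Q(\log Q)^k,\qquad \sum_{p\le Q}\frac{n_p}{p}=(\rho+1)\log\log Q+O(1).
\end{equation}

For $d\mid k$ let $K_d=\mq(e^{2\pi i/d})$, and let $\leg{\cdot}{\mathfrak a}_d$ be its $d$-th power residue symbol. If $p\nmid2k$, the characters of order $d$ modulo $p$ correspond bijectively to the prime ideals $\mathfrak p$ of $K_d$ of norm $p$, by $\chi_{\mathfrak p}(m)=\leg{m}{\mathfrak p}_d$.

\begin{lemma}\label{lem:charsum}
Let $\psi$ be a Dirichlet character modulo $R$, and let $m$ be a positive integer all of whose prime factors divide $R$. For $d\mid k$ define
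\[
\eta_d(\mathfrak a)=\psi(N\mathfrak a)\leg{m}{\mathfrak a}_d
\]
on the ideals of $K_d$ prime to $2kR$. If $\eta_d$ is nonprincipal for every $d\mid k$ with $d>1$, then for $Q\ge1$
\[
\sum_{\chi\in\X}\psi(q_\chi)\chi(m)e^{-q_\chi/Q}\ll R^{k/8}Q^{3/4}.
\]
\end{lemma}

\begin{proof}
By the correspondence above,
\begin{equation}\label{eq:factor}
\sum_{\chi\in\X}\frac{\psi(q_\chi)\chi(m)}{q_\chi^s}=\prod_{p\nmid2kR}\Big(1+\frac1{p^{s}}\sum_{\substack{d\mid k\\ d>1}}\ \sum_{N\mathfrak p=p}\eta_d(\mathfrak p)\Big)=Z(s)\prod_{\substack{d\mid k\\ d>1}}L(s,\eta_d).
\end{equation}
The Euler factors of $Z(s)$ are $1+O(p^{-2\,\mathrm{Re}\,s})$. So $Z(s)$ is holomorphic for $\mathrm{Re}\,s>1/2$ and is $O(1)$ for $\mathrm{Re}\,s\ge3/4$.

The extension $K_d(m^{1/d})/K_d$ is unramified outside $dm$ and tame outside $d$. Its conductor at the primes above $d$ is bounded in terms of $d$. Thus $\eta_d$ is a ray class character whose conductor has norm $O(R^{\varphi(d)})$. The $L$-functions in \eqref{eq:factor} are entire, and their degrees over $\mq$ add up to $k-1$. By the convexity bound their product is $O((R|s|)^{k/8})$ on $\mathrm{Re}\,s=3/4$; the omitted Euler factors cost only $R^\varepsilon$. Now integrate \eqref{eq:factor} against $\Gamma(s)Q^s$ and move the contour to this line.
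\end{proof}

When $\psi$ is principal and $m=1$, the series \eqref{eq:factor} has a pole of order $\rho+1$ at $s=1$. Only finitely many primitive characters with $\chi^k=\chi_0$ have conductor dividing a power of $2k$. So Delange's Tauberian theorem shows that, for fixed $r$,
\begin{equation}\label{eq:size}
\#\{\chi\text{ primitive}:\ \chi^k=\chi_0,\ q_\chi\le X,\ (q_\chi,r)=1\}\asymp_r X(\log X)^\rho.
\end{equation}
Applying this to the proper divisors of $k$, we see that the characters of order less than $k$ contribute $O(X(\log X)^{\rho-1})$.

\subsection{Facts about Gauss sums}
See \cite{BEW} for the classical formulas in this subsection. If $\xi$ and $\chi$ are primitive with coprime conductors, then
\begin{equation}\label{eq:twist}
\nt(\xi\chi)=[\xi,\chi]\,\nt(\xi)\nt(\chi).
\end{equation}
If the conductors are not coprime, then $[\xi,\chi]=0$. Similarly,
\begin{equation}\label{eq:Stwist}
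S(a,bq)=S(a\overline q,b)S(a\overline b,q),\qquad (b,q)=1.
\end{equation}
For $q$ squarefree and prime to $2ku$ we have
\begin{equation}\label{eq:Schar}
S(u,q)=\sum_{\chi\in\X,\ q_\chi=q}\overline\chi(u)\tau(\chi).
\end{equation}
For prime $q$ this follows by counting the solutions of $x^k\equiv y$ with characters, and \eqref{eq:twist} and \eqref{eq:Stwist} give the general case.

If $(u,b)=1$ then $S(u,b)\ll b^{1-1/k}$ (Theorem 4.2 of \cite{V}). Since $S(hu,hb)=hS(u,b)$, we have in general
\begin{equation}\label{eq:Sbound}
S(u,b)\ll(u,b)^{1/k}b^{1-1/k}.
\end{equation}

For odd $q>0$ put $\iota_q=1$ or $i$ according as $q\equiv1$ or $3\pmod4$. If $q$ is also squarefree, then Gauss's evaluation reads $\nt\big(\leg{\cdot}{q}\big)=\iota_q$. His formula for moduli divisible by $4$ can be written as
\begin{equation}\label{eq:gauss}
\iota_q\leg mq=\frac{1+i}{4\sqrt m}\sum_{y \bmod 4m}e\Big(-\frac{\overline q\,y^2}{4m}\Big),\qquad m\ge1,\quad(q,2m)=1.
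\end{equation}

Finally, we need a theorem of Weil \cite{W}. There is a unitary Hecke character $\lambda$ of $K_k$ such that
\begin{equation}\label{eq:weil}
\lambda(\mathfrak p)=\nt(\chi_{\mathfrak p})^{2k}
\end{equation}
for every prime $\mathfrak p\nmid2k$ of degree one. By Stickelberger's theorem this element of $K_k$ has valuation $\pm(k-2)$ at $\mathfrak p$. Hence $\lambda$ has infinite order when $k\ge3$.

\subsection{Two standard estimates}
Let $g$ be multiplicative and supported on squarefree integers, with $0\le g(p)\le k$. Then for $X\ge2$ (see Theorem 2.14 of \cite{MV})
\begin{equation}\label{eq:mult}
\sum_{q\le X}g(q)\ll\frac X{\log X}\exp\Big(\sum_{p\le X}\frac{g(p)}p\Big).
\end{equation}

For $X\ge2$ there is a function $h$ with $\int|h(t)|\,dt\ll\log X$ such that, for positive integers $n$, the integral $\int h(t)n^{it}\,dt$ equals $1$ if $n\le X$ and $0$ otherwise (Lemma 13.11 of \cite{IK}). So a condition $mn\le X$ can be removed from a bilinear form with arbitrary bounded coefficients at the cost of a factor $O(\log X)$. We refer to this as \emph{separating the variables}.

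\section{Proof of Theorem \ref{thm:main}}
The proof uses two bilinear estimates, stated in Lemma \ref{lem:bilinear} and proved in Section \ref{sec:sieve}. In this section implied constants may also depend on $a$. We take $X$ large and write
\[
\mathcal E(X)=\frac{(\log\log X)^{k+1}}{\log X}.
\]

Let $\mathcal B$ be the set of positive integers $b$ such that $p^2\mid b$ for every prime $p\mid b$ with $p\nmid2ak$. It has $O(t^{1/2})$ elements up to $t$, so
\begin{equation}\label{eq:Btail}
\sum_{b\in\mathcal B,\ b\ge t}b^{-1/2-1/k}\ll t^{-1/k},\qquad t\ge1.
\end{equation}
Every $c\ge1$ factors uniquely as $c=bq$, with $b\in\mathcal B$ and $q$ squarefree and prime to $2akb$. Put
\[
r_b=a^{k-1}b,\qquad R_b=4kr_b,\qquad
F_b(q)=\begin{cases}S(a\overline q,b),&(q,R_b)=1,\\0,&\text{otherwise}.\end{cases}
\]
The function $F_b$ has period $R_b$, and $F_b\ll b^{1-1/k}$ by \eqref{eq:Sbound}. From \eqref{eq:Stwist} and \eqref{eq:Schar} we get
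\begin{equation}\label{eq:expand}
\sum_{c\le X}S(a,c)=\sum_{\substack{b\in\mathcal B\\ b\le X}}\ \sum_{\chi\in\X(X/b)}\sqrt{q_\chi}\ \nt(\chi)\chi(r_b)F_b(q_\chi).
\end{equation}

Let $H=(\log X)^{k(k+1)}$. By \eqref{eq:count} and \eqref{eq:Btail}, the terms with $b>H$ contribute $O(X^{3/2}/\log X)$. Among the terms with $b\le H$, let $\M_1$ be the contribution of the real characters and $\M_2$ that of the nonreal characters. Theorem \ref{thm:main} then follows from

\begin{lemma}\label{lem:M}
If $k$ is even, then
\begin{equation}\label{eq:M1}
\M_1=\frac{1+i}{3\sqrt{a_0}}X^{3/2}+O\Big(\frac{X^{3/2}}{\log X}\Big).
\end{equation}
If $k$ is odd, then $\M_1\ll H^2$. In both cases
\begin{equation}\label{eq:M2}
\M_2\ll X^{3/2}\mathcal E(X).
\end{equation}
\end{lemma}

For odd $k$ the only real character in $\X$ has conductor $1$, so the bound for $\M_1$ is trivial. The next two subsections prove \eqref{eq:M1}, and the third proves \eqref{eq:M2}.

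\subsection{Evaluating $\M_1$}
Let $k$ be even. The real characters in $\X$ are the symbols $\leg{\cdot}{q}$ with $q$ squarefree and prime to $2k$. As $k-1$ is odd,
\[
\M_1=\sum_{\substack{b\in\mathcal B\\ b\le H}}\ \sum_{\substack{q\le X/b\\ (q,R_b)=1}}\mu^2(q)\sqrt q\ \iota_q\leg{ab}{q}S(a\overline q,b).
\]
The product of the last three factors depends only on $q$ modulo $4ab$, which divides $R_b$. Let $m(b)$ be its mean over the reduced classes, so that $m(b)\ll b^{1-1/k}$. A reduced class modulo $R_b$ contains $\delta(b)Y/\varphi(R_b)+O(\sqrt Y)$ squarefree integers up to $Y$, where
\[
\delta(b)=\prod_{p\mid2akb}(1-p^{-1})\prod_{p\nmid2akb}(1-p^{-2}).
\]
We apply partial summation and then complete the sum over $b$ using \eqref{eq:Btail}. This gives
\begin{equation}\label{eq:M1a}
\M_1=\frac23X^{3/2}\sum_{b\in\mathcal B}\frac{\delta(b)m(b)}{b^{3/2}}+O\big(H^3X+H^{-1/k}X^{3/2}\big).
\end{equation}

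To compute $m(b)$, put $D(x,y)=y^2-4a^2x^k$. By \eqref{eq:gauss},
\[
\iota_q\leg{ab}qS(a\overline q,b)=\frac{1+i}{4\sqrt{ab}}\sum_{x \bmod b}\ \sum_{y \bmod 4ab}e\Big(-\frac{\overline q\,D(x,y)}{4ab}\Big).
\]
Averaging over $q$ produces a Ramanujan sum $c_n(\cdot)$ with $n=4ab$. Thus
\[
m(b)=(1+i)\sqrt a\ b^{3/2}w(4ab),\qquad\text{where}\quad w(n)=\frac1{n^2}\sum_{x,y \bmod n}\frac{c_n(D(x,y))}{\varphi(n)}.
\]
The main term of \eqref{eq:M1a} is therefore
\begin{equation}\label{eq:M1b}
\frac23(1+i)\sqrt a\ \mathfrak S\,X^{3/2},\qquad \mathfrak S=\sum_{b\in\mathcal B}\delta(b)w(4ab).
\end{equation}
The series converges absolutely by \eqref{eq:Btail}.

\subsection{Computing $\mathfrak S$}
The function $w$ is multiplicative, so $\mathfrak S=\prod_p\mathfrak S_p$. Fix $p$, and let $\pi_n$ be the Haar measure of the set of $(x,y)\in\mz_p^2$ with $p^n\mid D(x,y)$. The usual evaluation of $c_{p^n}$ gives
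\begin{equation}\label{eq:w}
(1-p^{-1})w(p^n)=\pi_n-p^{-1}\pi_{n-1},\qquad n\ge1.
\end{equation}
We claim that, with $v=v_p(4a)$,
\begin{equation}\label{eq:Sp}
\mathfrak S_p=(1-p^{-1})\sum_{n\ge v}w(p^n).
\end{equation}
For $p\mid2ak$ this is immediate. For $p\nmid2ak$ we have $v=0$ and
\[
\mathfrak S_p=1-p^{-2}+(1-p^{-1})\sum_{n\ge2}w(p^n).
\]
In this case $\pi_1=(2p-1)/p^2$, so $w(p)=1/p$ by \eqref{eq:w}, and \eqref{eq:Sp} holds again.

Since $k$ is even, $D(x,y)=(y-2ax^{k/2})(y+2ax^{k/2})$. Each factor is uniformly distributed in $\mz_p$. Hence
\begin{equation}\label{eq:total}
\sum_{n\ge1}\pi_n=\int_{\mz_p^2}v_p(D(x,y))\,dx\,dy=\frac2{p-1}=\sum_{n\ge1}p^{-\lceil n/2\rceil}.
\end{equation}
This is the reason that the main term does not depend on $k$.

If $v=0$, then \eqref{eq:w}--\eqref{eq:total} give
\[
\mathfrak S_p=1-\frac1p+\Big(1-\frac1p\Big)\frac2{p-1}-\frac1p=1.
\]
Suppose $v\ge1$. For $n\le v$ the condition $p^n\mid D(x,y)$ says that $p^n\mid y^2$, so $\pi_n=p^{-\lceil n/2\rceil}$. By \eqref{eq:total}, the sums of $\pi_n$ and of $p^{-\lceil n/2\rceil}$ over $n\ge v$ then agree. Therefore
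\[
\mathfrak S_p=(1-p^{-1})\sum_{n\ge v}p^{-\lceil n/2\rceil}-p^{-1-\lceil(v-1)/2\rceil}=p^{-\lceil v/2\rceil},
\]
as one checks separately for odd and even $v$. Taking the product over $p$, we find $\mathfrak S=(4aa_0)^{-1/2}$. With \eqref{eq:M1a} and \eqref{eq:M1b}, this proves \eqref{eq:M1}.

\subsection{Estimating $\M_2$}
The required cancellation is contained in

\begin{lemma}\label{lem:nonreal}
Fix $B>0$. Let $r$ and $R$ be positive integers with $4kr\mid R$ and $R\le(\log X)^B$. Let $F$ be a function of period $R$, supported on the integers prime to $R$, with $|F|\le1$. Then
\[
\sum_{\substack{\chi\in\X(X)\\ \chi\ \mathrm{nonreal}}}\nt(\chi)\chi(r)F(q_\chi)\ll_BX\mathcal E(X).
\]
\end{lemma}

To deduce \eqref{eq:M2}, let $b\le H$ and consider the sum of $\nt(\chi)\chi(r_b)F_b(q_\chi)$ over the nonreal $\chi\in\X(t)$. We bound it by \eqref{eq:count} for $t\le\sqrt X$, and by Lemma \ref{lem:nonreal} with $B=k(k+1)+1$ for $\sqrt X<t\le X/b$. In both cases it is $\ll b^{1-1/k}(X/b)\mathcal E(X)$. Partial summation and \eqref{eq:Btail} now give
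\[
\M_2\ll X^{3/2}\mathcal E(X)\sum_{b\in\mathcal B}b^{-1/2-1/k}\ll X^{3/2}\mathcal E(X).
\]

For the proof of Lemma \ref{lem:nonreal} we use two consequences of Theorem \ref{thm:sieve}.

\begin{lemma}\label{lem:bilinear}
Let $j,r\ge1$ be integers, and let $F$ have period $R$ and satisfy $|F|\le1$. Let $2\le z\le y=X^{1/(5k)}$, and let $\mathcal Q\subset\mathcal P_j$ be a set of characters with conductors in $(z,y]$. Then
\begin{equation}\label{eq:bil1}
\sum_{\substack{\chi\in\X(X)\\ \chi\text{ has a component in }\mathcal Q}}\nt(\chi)^j\chi(r)F(q_\chi)\ll RX(\log X)^{k+2}z^{-1/2}.
\end{equation}
Moreover, if $Q,N\ge2$ and $|\beta_n|\le1$, then
\begin{equation}\label{eq:bil2}
\sum_{\chi\in\X(Q)}\Big|\sumflat_{n\le N}\beta_n\chi(n)\Big|\ll QN(\log QN)^{5k}\min(Q,N)^{-1/(16k)}.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:nonreal}]
Put $y=X^{1/(5k)}$ and $z=(\log X)^A$, where $A=16k(B+5k+4)$. Let $\mathcal Q$ consist of all elements of $\mathcal P_1$ with conductor in $(z,y]$. Every character with a component in $\mathcal Q$ is nonreal, and by \eqref{eq:bil1} these characters contribute $O(X/\log X)$.

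Each remaining character factors uniquely as $\chi=\xi\cdot\leg{\cdot}{n}$, where $\xi$ is the product of the nonreal components. Its conductor $q=q_\xi$ exceeds $1$ and has no prime factor in $(z,y]$. The integer $n$ is squarefree and prime to $2kq$. We distinguish three ranges.

\emph{The range $n\le z$.} We count these terms with \eqref{eq:mult}, taking $g(p)=0$ for $z<p\le y$ and $g(p)=k$ otherwise. Their number is
\[
\ll\sum_{n\le z}\frac{X}{n\log X}(\log z)^k\ll_B X\mathcal E(X).
\]
For odd $k$ we always have $n=1$, and the proof is complete.

Now let $k$ be even, and put $\xi'=\xi\cdot\leg{\cdot}{q}$. The components of $\xi$ are nonreal, so $\xi'$ lies in $\X$ and has conductor $q$. The map $\xi\mapsto\xi'$ is injective. By \eqref{eq:twist} and quadratic reciprocity,
\begin{equation}\label{eq:split}
\nt(\chi)\chi(r)F(qn)=\nt(\xi)\xi(r)\,\xi'(n)\,\Phi(q,n),
\end{equation}
where
\[
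\Phi(q,n)=(-1)^{(q-1)(n-1)/4}\,\iota_n\leg rnF(qn)
\]
if $(qn,R)=1$, and $\Phi(q,n)=0$ otherwise. The function $\Phi$ is bounded by $1$ and has period $R$ in each variable. The right side of \eqref{eq:split} vanishes unless $(n,2kq)=1$ and $(q,R)=1$. So we may let $n$ run over all squarefree integers, and assume that $(q,R)=1$.

\emph{The range $n>z$, $q\le z$.} Write $\mu^2(n)=\sum_{h^2\mid n}\mu(h)$. For each $h$, the function $m\mapsto\xi'(h^2m)\Phi(q,h^2m)$ has period $qR$. It has mean zero by the Chinese remainder theorem, because $\xi'$ is nonprincipal. Hence the sum over $n$ is $O(qR\sqrt X)$, and this range contributes $O(z^3R\sqrt X)$.

\emph{The range $n>z$, $q>z$.} Divide it into $O(\log^2X)$ boxes $Q<q\le2Q$, $N<n\le2N$, with $Q,N\ge z$ and $QN\le X$. In each box, fix the class of $q$ modulo $R$, so that $\Phi$ depends only on $n$, and separate the variables in $qn\le X$. Applying \eqref{eq:bil2} to the characters $\xi'$, we find that this range contributes
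\[
\ll RX(\log X)^{5k+3}z^{-1/(16k)}\ll X/\log X.\qedhere
\]
\end{proof}

\section{The large sieve for Gauss sums}\label{sec:sieve}
It remains to prove Theorems \ref{thm:sieve} and \ref{thm:equi} and Lemma \ref{lem:bilinear}.

\subsection{Proof of Theorem \ref{thm:sieve}}
In both inequalities we majorize the condition $q_\chi\le Q$ by $e^{1-q_\chi/Q}$ and expand the square.

Consider first \eqref{eq:LS1}. At most $k$ characters $\xi$ share a conductor. So by \eqref{eq:count}, the pairs $\xi_1,\xi_2$ with equal conductors contribute $O(Q(\log Q)^k\sum|\alpha_\xi|^2)$. Suppose that the conductors $\ell_1,\ell_2$ are distinct. Then
\[
[\xi_1,\chi]^j\,\overline{[\xi_2,\chi]}^{\,j}=\psi(q_\chi)\chi(m),
\]
where
\[
\psi=(\xi_1\overline{\xi_2})^j \bmod \ell_1\ell_2,\qquad m=m_0^j,\qquad m_0=\ell_1\ell_2^{k-1}.
\]
We claim that the characters $\eta_d$ of Lemma \ref{lem:charsum} are all nonprincipal.

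Suppose instead that $\eta_d$ is principal, so that
\begin{equation}\label{eq:principal}
\leg{m}{\mathfrak p}_d=\overline\psi(N\mathfrak p)\qquad\text{for all primes }\mathfrak p\nmid2k\ell_1\ell_2\text{ of }K_d.
\end{equation}
Then each such $\mathfrak p$ with $N\mathfrak p\equiv1\pmod{\ell_1\ell_2}$ splits completely in $K_d(m^{1/d})$. These are the primes that split completely in $K_d(e^{2\pi i/(\ell_1\ell_2)})$. By Chebotarev's theorem, this cyclotomic field therefore contains the positive real number $m^{1/d}$.

Put $d'=d/(d,j)$. Then $\mq(m^{1/d})=\mq(m_0^{1/d'})$, and $x^{d'}-m_0$ is Eisenstein at $\ell_1$. As a subfield of a cyclotomic field, this field is normal over $\mq$, so it contains all the roots of $x^{d'}-m_0$. It is also real, and hence $d'\le2$.

Thus $d\mid2j$, and the left side of \eqref{eq:principal} is always $\pm1$. It follows that $\xi_1(p)^{2j}=1$ for all large primes $p\equiv1\pmod{d\ell_2}$. Since $\ell_1\nmid d\ell_2$, these primes meet every reduced class modulo $\ell_1$. So $\xi_1^{2j}$ is principal, contrary to $\xi_1\in\mathcal P_j$. This proves the claim.

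Lemma \ref{lem:charsum}, with $R=\ell_1\ell_2\le L^2$, now shows that the pairs with distinct conductors contribute
\[
\ll L^{k/4}Q^{3/4}\Big(\sum_{q_\xi\le L}|\alpha_\xi|\Big)^2\ll L^{1+k/4}Q^{3/4}\sum_\xi|\alpha_\xi|^2.
\]
Since $1+k/4\le k$, we obtain \eqref{eq:LS1}.

For \eqref{eq:LS2}, the diagonal terms are handled in the same way. If $n_1\ne n_2$, take $\psi$ principal modulo $R=n_1n_2$ and $m=n_1n_2^{k-1}$, so that $\chi(n_1)\overline\chi(n_2)=\psi(q_\chi)\chi(m)$. Some prime $\ell\nmid2k$ divides exactly one of $n_1$ and $n_2$. It is unramified in $K_d$, and $v_\ell(m)\equiv\pm1\pmod d$. Hence for $d>1$ the number $m$ is not a $d$-th power in $K_d$, and $\eta_d$ is nonprincipal. Lemma \ref{lem:charsum} completes the proof as before. \qed

\subsection{Proof of Theorem \ref{thm:equi}}
Implied constants may now depend on $j$ and $r$. Factor each character in \eqref{eq:weyl} as $\xi\chi$, where $q_\xi$ divides a power of $2k$ and $\chi\in\X$. There are finitely many choices of $\xi$. By \eqref{eq:twist}, it suffices to prove that
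\[
T=\sum_{\chi\in\X(X)}\nt(\chi)^j\chi(r')F(q_\chi)\ll X(\log X)^{\rho-1/16},
\]
where $r'=rq_\xi^j$ and $F=\xi^j$ are fixed.

Suppose first that $k\nmid2j$. Take $z=(\log X)^{2k+6}$ and $y=X^{1/(5k)}$. Let $\mathcal Q$ be the set of characters of order $k$ and prime conductor in $(z,y]$. Then $\mathcal Q\subset\mathcal P_j$, so by \eqref{eq:bil1} the characters with a component in $\mathcal Q$ contribute $O(X/\log X)$. By \eqref{eq:mult} and \eqref{eq:count}, the number of other characters is
\[
\ll X(\log X)^\rho\exp\Big(-\sum_{\substack{z<p\le y\\ p\equiv1 \bmod k}}\frac{\varphi(k)}p\Big)\ll X(\log X)^{\rho-1}\log\log X.
\]

Now suppose that $k\mid2j$. If $\chi$ has conductor $q$ and components $\chi_p$, then
\[
\nt(\chi)^j=\prod_{p\mid q}\chi_p(q/p)^j\,\nt(\chi_p)^j.
\]
Each $\chi_p^j$ is principal or quadratic, so it is determined by the order of $\chi_p$. We group the terms of $T$ according to $q$ and the orders of the components. Writing $u(\chi)=\chi(r')\nt(\chi)^j$, we get
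\[
|T|\le\sumflat_{q\le X}\ \prod_{p\mid q}g(p),\qquad g(p)=\sum_{\substack{d\mid k\\ d>1}}\Big|\sum_{\substack{\chi \bmod p\\ \mathrm{ord}\,\chi=d}}u(\chi)\Big|.
\]

Let $p\nmid2kr'$, and pair each character $\chi$ of order $k$ with $\overline\chi\ne\chi$. We have $u(\overline\chi)=\pm\overline{u(\chi)}$, so $|u(\chi)+u(\overline\chi)|=|1\pm u(\chi)^2|$. For $|t|=1$,
\[
2-|1+t|\ge\tfrac14|1-t|^2\ge\tfrac1{16}|1-t^2|^2=\tfrac18(1-\mathrm{Re}\,t^2).
\]
Consequently, with $\mathfrak p$ running over primes of $K_k$,
\[
g(p)\le n_p-\frac1{16}\sum_{N\mathfrak p=p}\big(1-\mathrm{Re}\,u(\chi_{\mathfrak p})^4\big).
\]
By \eqref{eq:weil}, $u(\chi_{\mathfrak p})^4=\leg{r'}{\mathfrak p}_k^4\lambda(\mathfrak p)^{2j/k}$. This is the value at $\mathfrak p$ of a unitary Hecke character, which is nontrivial because $\lambda$ has infinite order. Hecke's prime ideal theorem shows that the sum of $u(\chi_{\mathfrak p})^4/N\mathfrak p$ over the degree one primes of norm at most $X$ is $O(1)$. Hence
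\[
\sum_{p\le X,\ p\nmid2k}\frac{g(p)}p\le\Big(\rho+1-\frac1{16}\Big)\log\log X+O(1),
\]
and \eqref{eq:mult} gives the required bound for $T$.

This proves \eqref{eq:weyl}. Equidistribution follows from Weyl's criterion, \eqref{eq:size}, and the remark after \eqref{eq:size}. \qed

\subsection{Proof of Lemma \ref{lem:bilinear}, estimate \eqref{eq:bil1}}
We use a weight of the kind introduced by Ramar\'e (see Chapter 17 of \cite{FI}). Let $\nu(\chi)$ be the number of components of $\chi$ that lie in $\mathcal Q$. A character with $\nu\ge1$ such components can be written in exactly $\nu$ ways as $\xi\chi$, with $\xi\in\mathcal Q$, $\chi\in\X$ and $(q_\xi,q_\chi)=1$. In each of these $\nu=1+\nu(\chi)$. By \eqref{eq:twist}, the sum in \eqref{eq:bil1} equals
\[
\sum_{\substack{\xi\in\mathcal Q,\ \chi\in\X\\ q_\xi q_\chi\le X}}\nt(\xi)^j\xi(r)\ \frac{\nt(\chi)^j\chi(r)}{1+\nu(\chi)}\ F(q_\xi q_\chi)\ [\xi,\chi]^j.
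\]
No coprimality condition is needed here, since $[\xi,\chi]$ vanishes when it fails.

Divide the range of $q_\xi$ into $O(\log X)$ intervals $(L,2L]$ with $z\le L\le y$, so that $q_\chi\le Q=X/L$. Fix the class of $q_\xi$ modulo $R$ and separate the variables. At the cost of a factor $O(R\log^2X)$, we are left with sums
\[
\sum_{\chi\in\X(Q)}\Big|\sum_{\xi\in\mathcal Q,\ q_\xi\le2L}\alpha_\xi[\xi,\chi]^j\Big|,\qquad|\alpha_\xi|\le1.
\]
Since $L^{4k+1}\le X$, we have $\Delta(Q,2L)\ll Q(\log X)^k$. By Cauchy's inequality, \eqref{eq:count} and \eqref{eq:LS1}, each such sum is
\[
\ll QL^{1/2}(\log X)^k\le X(\log X)^kz^{-1/2}.
\]
This proves \eqref{eq:bil1}. \qed

\subsection{Proof of Lemma \ref{lem:bilinear}, estimate \eqref{eq:bil2}}
If $N\le Q^{1/(4k)}$, then $\Delta(Q,N)\ll Q(\log Q)^k$. Cauchy's inequality and \eqref{eq:LS2} bound the sum in \eqref{eq:bil2} by $O(QN^{1/2}(\log Q)^k)$, which suffices.

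Otherwise put $v=8k$, so that $N^v>Q^2$. The $v$-th power of the inner sum has the form $\sum_{m\le N^v}\gamma_m\chi(m)$, where $|\gamma_m|$ is at most the $v$-fold divisor function of $m$. The classical large sieve for primitive characters (Theorem 7.13 of \cite{IK}) gives
\[
\sum_{\chi\in\X(Q)}\Big|\sumflat_{n\le N}\beta_n\chi(n)\Big|^{2v}\ll(Q^2+N^v)\sum_m|\gamma_m|^2\ll N^{2v}(\log N)^{v^2}.
\]
By H\"older's inequality and \eqref{eq:count}, the sum in \eqref{eq:bil2} is
\[
\ll|\X(Q)|^{1-1/(2v)}N(\log N)^{v/2}\ll Q^{1-1/(16k)}N(\log QN)^{5k},
\]
as required. \qed

\begin{thebibliography}{FIMR}
\bibitem[BY]{BY} Baier, S.; Young, M. P. {\it Mean values with cubic characters.} J. Number Theory 130 (2010), 879--903.
\bibitem[BR]{BR} Balestrieri, F.; Rome, N. {\it Average Bateman--Horn for Kummer polynomials.} arXiv:2005.11835.
\bibitem[BEW]{BEW} Berndt, B. C.; Evans, R. J.; Williams, K. S. {\it Gauss and Jacobi Sums.} Wiley, New York, 1998.
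\bibitem[C]{C} {\it Cubic exponential sums over number fields: first moment and sign changes.} Preprint, arXiv:2612.29720.
\bibitem[E]{E} Elliott, P. D. T. A. {\it On the mean value of $f(p)$.} Proc. London Math. Soc. (3) 21 (1970), 28--96.
\bibitem[FM]{FM} Fouvry, \'E.; Michel, P. {\it Sommes de modules de sommes d'exponentielles.} Pacific J. Math. 209 (2003), 261--288.
\bibitem[FI]{FI} Friedlander, J.; Iwaniec, H. {\it Opera de Cribro.} AMS Colloquium Publications 57, Providence, RI, 2010.
\bibitem[FIMR]{FIMR} Friedlander, J.; Iwaniec, H.; Mazur, B.; Rubin, K. {\it The spin of prime ideals.} Invent. Math. 193 (2013), 697--749.
\bibitem[HP]{HP} Heath-Brown, D. R.; Patterson, S. J. {\it The distribution of Kummer sums at prime arguments.} J. Reine Angew. Math. 310 (1979), 111--130.
\bibitem[He]{He} Herman, P. E. {\it On Patterson's conjecture: sums of quartic exponential sums.} arXiv:1305.1243.
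\bibitem[IK]{IK} Iwaniec, H.; Kowalski, E. {\it Analytic Number Theory.} AMS Colloquium Publications 53, Providence, RI, 2004.
\bibitem[KS]{KS} Kowalski, E.; Soundararajan, K. {\it Exponential sums, twisted multiplicativity and moments.} arXiv:2107.06527.
\bibitem[LP]{LP} Livn\'e, R.; Patterson, S. J. {\it The first moment of cubic exponential sums.} Invent. Math. 148 (2002), 79--116.
\bibitem[MV]{MV} Montgomery, H. L.; Vaughan, R. C. {\it Multiplicative Number Theory I: Classical Theory.} Cambridge University Press, 2007.
\bibitem[P1]{P1} Patterson, S. J. {\it The distribution of general Gauss sums and similar arithmetic functions at prime arguments.} Proc. London Math. Soc. (3) 54 (1987), 193--215.
\bibitem[P2]{P2} Patterson, S. J. {\it On the distribution of certain Hua sums, II.} Asian J. Math. 6 (2002), 719--729.
\bibitem[P3]{P3} Patterson, S. J. {\it The asymptotic distribution of exponential sums, I.} Experiment. Math. 12 (2003), 135--153.
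\bibitem[V]{V} Vaughan, R. C. {\it The Hardy--Littlewood Method.} Second edition. Cambridge University Press, 1997.
\bibitem[W]{W} Weil, A. {\it Jacobi sums as ``Gr\"ossencharaktere''.} Trans. Amer. Math. Soc. 73 (1952), 487--495.
\end{thebibliography}
\end{document}
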